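\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\title{Density of Phases in Large Constrained Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider large dense graphs in which finitely many subgraph densities are
prescribed. A phase of such a model is a connected open set of constraint values
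on which the entropy is real analytic. We prove that in every model whose phase
space has nonempty interior, the phases fill an open dense subset of the phase
space, as conjectured by Kenyon, Radin, Ren and Sadun. The subgraphs are
arbitrary, and nothing is assumed about the entropy maximizers. The proof shows
that every maximizer in every phase is multipodal, and that on an open dense set
a maximizer can be chosen with analytically varying parameters. For constraints
on edges and one other graph we deduce that, in phases above the
Erd\H{o}s-R\'enyi curve, all maximizers are monotone.
\end{abstract}

\section{Introduction}

Fix finitely many subgraphs, and consider the graphs on $n$ vertices in which
their densities are close to a given vector $\tau$. By the large deviations
theorem of Chatterjee and Varadhan \cite{CV}, the number of these graphs grows
at a rate $s(\tau)$ found by maximizing an entropy over graphons, and the
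maximizers describe almost all of the graphs \cite{RS1}. The feasible $\tau$ make
up the \emph{phase space}, and a connected open set on which $s$ is real analytic
is a \emph{phase}. These terms come from statistical mechanics, and they suggest
that each choice of subgraphs has a phase diagram: regions of analytic behavior,
separated by a thin set of transitions. Our purpose is to prove that this is so.

Kenyon, Radin, Ren and Sadun \cite{KRRS1} showed that under constraints on edges
and $k$-stars the maximizers are \emph{multipodal}, that is, step functions. They
asked whether phases are multipodal in all models, and whether maximizers above
the Erd\H{o}s-R\'enyi curve are monotone. In \cite{KRRS2} they gave the first
proof that a phase exists, in a thin region above that curve, and conjectured
that phases are open and dense in the phase space. Further phases have since been
found in the edge/2-star model \cite{RS2} and in the edge/triangle model, where
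they lie near the Erd\H{o}s-R\'enyi curve or near the boundary \cite{NRS,RS3}.
Bipodal optimizers in the related upper tail problem are obtained in
\cite{LIKNY}. Each of these results treats particular constraints, and rests on
identifying the maximizer.

The general statement closest to ours is in a preprint of Alvarado, Ramon and
Wang \cite{ARW}. For analytically independent constraints it announces a step
function maximizer for almost every $\tau$, with an additional isolation
hypothesis needed to cover all maximizers. An almost everywhere statement does not
by itself produce an open set on which $s$ is analytic, and we make no use of
that work.

Our main result, Theorem \ref{main}, proves the conjecture of \cite{KRRS2} for all
models, including those with signed or induced densities. It also gives a positive
answer to the first question of \cite{KRRS1}. Theorem \ref{monotone} answers the
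second question within phases, and so on an open dense set.

The difficulty is that $s$ is not concave and, in general, is only known to be
upper semicontinuous. Moreover the derivatives of the constraints may be linearly
dependent at a maximizer, in which case Lagrange multipliers need not exist. We
must exclude the possibility that such degeneracies, or an unbounded number of
podes, occur densely in some region. Section \ref{SEC:multi} supplies the local
tool: a critical point of the Lagrangian with finitely many unstable directions
is multipodal. Section \ref{SEC:space} proves the main theorem, by showing that in
any open set a maximizer with the relevant kind of degeneracy can be traded for
less degenerate ones.

Several ideas are borrowed. The use of an analytic function to count vertex types
goes back to \cite{KRRS1}, and variations of whole columns of a graphon are
developed in \cite{RS3}. Exponentiating a kernel inequality is Schoenberg's device
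\cite{Sch}. The plan of Section \ref{SEC:space}, to work at points where the value
function is touched from one side and to choose one of extremal rank, comes from
Agrachev's proof that sub-Riemannian distances have points of smoothness
\cite{Ag}. That proof relies on a continuous value function and on a finite
dimensional family of extremals, neither of which is given here.

\section{Notation and background}
\label{SEC:notation}

A \emph{graphon} is a symmetric measurable function $g:[0,1]^2\to[0,1]$. The
density of a finite simple graph $H$ in $g$, and the entropy of $g$, are
\[
t_H(g)=\int\prod_{ij\in E(H)}g(x_i,x_j)\,dx,\qquad
\cS(g)=\frac12\iint S(g(x,y))\,dx\,dy,
\]
where $S(w)=-w\log w-(1-w)\log(1-w)$. A \emph{model} is a vector
$t=(t_1,\dots,t_\ell)$ of finite real linear combinations of densities. Its phase
space $\cP\subset\R^\ell$ is the range of $t$. We assume throughout that $\cP$
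has nonempty interior. This holds whenever the $t_i$ are the densities of distinct
connected graphs with at least one edge \cite{ELS}. For $\tau\in\cP$ put
\[
s(\tau)=\max\{\cS(g):t(g)=\tau\}\in[0,1/2].
\]
A graphon attaining this value is a \emph{maximizer at $\tau$}. A graphon is
\emph{$M$-podal} if $[0,1]$ can be divided into $M$ measurable sets, the podes,
on whose pairwise products it is almost everywhere constant. It is
\emph{multipodal} if this holds for some finite $M$.

A \emph{relabeling} is a measure-preserving bijection of $[0,1]$, applied to both
variables. Every sequence of graphons has a subsequence which converges in cut
norm after relabeling. In that norm $t$ is continuous and $\cS$ is upper
semicontinuous \cite{Lov,CV}. Hence maximizers exist and $s$ is upper
semicontinuous. Both $t$ and $\cS$ are continuous in $L^1$.

\begin{lemma}\label{compact}
If $t(g_n)\to\tau$ and $\liminf\cS(g_n)\ge s(\tau)$, then after relabeling a
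subsequence of the $g_n$ converges in $L^1$ to a maximizer at $\tau$.
\end{lemma}

\begin{proof}
We may assume $g_n\to g$ in cut norm. Then $g$ is a maximizer at $\tau$ and
$\cS(g_n)\to\cS(g)$. Since $S''\le-4$,
\[
\cS\bigl(\tfrac12(g_n+g)\bigr)\ge\tfrac12\bigl(\cS(g_n)+\cS(g)\bigr)
+\tfrac14\|g_n-g\|_2^2 .
\]
The upper limit of the left side is at most $\cS(g)$, so $\|g_n-g\|_2\to0$.
\end{proof}

The next lemma is our substitute for continuity of $s$.

\begin{lemma}\label{quasi}
For $\tau\in\cP$ and $\eta>0$ there is a nonempty open subset of $\R^\ell$,
contained in $\cP$ and within distance $\eta$ of $\tau$, on which
$s>s(\tau)-\eta$. Consequently, if $D$ is dense in an open set $U\subset\cP$ and
$\tau\in U$, there are $\tau_n\in D$ with $\tau_n\to\tau$ and
$s(\tau_n)\to s(\tau)$.
\end{lemma}

\begin{proof}
On step graphons with $2^j$ equal intervals, $t$ is a polynomial map defined on a
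cube. The Zariski closures of its images are irreducible and increase with $j$, so
they are eventually constant. The final one contains $\cP$, by $L^1$
approximation, and so equals $\R^\ell$. Thus for large $j$ the Jacobian has rank
$\ell$ on a dense subset of the cube. Approximate a maximizer at $\tau$ in $L^1$
by such a point in the interior of the cube, and take the image of a small
neighborhood of that point. The last assertion follows from upper semicontinuity.
\end{proof}

We will vary both the weights of vertices and the probabilities of edges. A
\emph{variation} is a pair $v=(u,\phi)$, with $u\in L^\infty[0,1]$ of mean zero
and $\phi\in L^\infty([0,1]^2)$ symmetric. For $\|u\|_\infty<1$ let $g^v$ be the
kernel
\[
\frac{g\,e^{\phi}}{1-g+g\,e^{\phi}}
\quad\text{on the probability space}\quad([0,1],(1+u)\,dx).
\]
A change of variable makes this an ordinary graphon. On any finite dimensional
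space of variations, $t(g^v)$ and $\cS(g^v)$ are smooth near $v=0$. Their
derivatives of each order are bounded uniformly in $g$ and continuous in
$g\in L^1$. This is true even if $g$ takes the values $0$ and $1$, because
$w(1-w)S'(w)$ is continuous on $[0,1]$. We write $dt_g$, $d^2t_g$, and so on, for
the derivatives at $v=0$. Let $R(g)\subset\R^\ell$ be the range of $dt_g$, and
put $\rank g=\dim R(g)$.

For $p\in\R^\ell$, call $(g,p)$ \emph{stable} if
\begin{itemize}
\item $0<g<1$ almost everywhere and $d(\cS-p\cdot t)_g=0$;
\item $d^2(\cS-p\cdot t)_g$ is not positive definite on any space of variations of
dimension $\ell+1$.
\end{itemize}
To write these conditions out, let $-p\cdot t=\sum_Hc_Ht_H$. For distinct vertices
$i,j$ of $H$, let $H_{ij}(x,y)$ be the integral defining $t_H(g)$, with $x_i=x$
and $x_j=y$ held fixed and with the factor $g(x_i,x_j)$ omitted if it occurs.
Summing over ordered pairs, put
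\[
L=\sum_Hc_H\sum_{i,j\ \rm adjacent}H_{ij},\qquad
N=\sum_Hc_H\sum_{i,j\ \rm nonadjacent}H_{ij}.
\]
Stationarity in $\phi$ is the Euler-Lagrange equation
\begin{equation}\label{EL}
g=\sigma(L),\qquad \sigma(w)=\frac{e^w}{1+e^w}.
\end{equation}
Given (\ref{EL}) we have $S(g)+gL=\log(1+e^L)$, so the second derivative of
$\cS-p\cdot t$ in the direction $(u,0)$ is
\begin{equation}\label{hessian}
\iint(K+N)(x,y)\,u(x)u(y)\,dx\,dy,\qquad K=\log(1+e^L).
\end{equation}
Note that $|L|$ is at most a constant times $|p|$. It follows that \emph{stability
is a closed condition}: if $(g_n,p_n)$ are stable, $g_n\to g$ in $L^1$ and
$p_n\to p$, then $(g,p)$ is stable.

Finally, we say that $\tau\in\cP$ is \emph{supported}, with slope $p$, if
\begin{equation}\label{support}
s(\tau')\le s(\tau)+p\cdot(\tau'-\tau)+o(|\tau'-\tau|)
\qquad(\tau'\to\tau,\ \tau'\in\cP).
\end{equation}
Every point of a phase is supported. Supported points are also dense in the
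interior of $\cP$: for large $A$, the maximum of $s(\tau)-A|\tau-\tau_1|^2$ over a
small ball centered at $\tau_1$ is attained inside the ball.

\begin{lemma}\label{supported}
Let $\tau$ be supported with slope $p$, and let $g$ be any maximizer at $\tau$.
Then $(g,p)$ is stable, and $d^2(\cS-p\cdot t)_g\le0$ on $\ker dt_g$.
\end{lemma}

\begin{proof}
Suppose $g\in\{0,1\}$ on a set of positive measure. Then $(1-\eps)g+\eps/2$ gains
entropy of order at least $\eps\log(1/\eps)$, while $t$ changes by $O(\eps)$. This
contradicts (\ref{support}). Next apply (\ref{support}) to $g^{\eps v}$, with
$\eps$ of either sign. The error term is $o(\eps)$, which gives stationarity. If
$v\in\ker dt_g$ the error term is $o(\eps^2)$, which gives the inequality. As
$\ker dt_g$ has codimension at most $\ell$, the pair is stable.
\end{proof}

\section{Multipodal Structure}
\label{SEC:multi}

\begin{theorem}\label{step}
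If $(g,p)$ is stable, then $g$ is multipodal.
\end{theorem}

The idea is as follows. The kernels $L$ and $N$ are polynomials in the columns of
$g$, so stability bounds $K=\log(1+e^L)$ above by a polynomial kernel. Such a
bound forces $K$ to continue analytically over a complexification of the set of
columns. There $1+e^L$ has no zeros, so $\sigma(L)$ is a holomorphic function
omitting $0$ and $1$. If there were infinitely many columns, Landau's theorem
would give a nonzero bounded holomorphic function tending to zero at infinity,
contrary to the maximum principle. The complication is that finitely many
coordinates of a column may escape the control of Landau's theorem. We will
remove these one at a time.

We use standard facts about reduced complex spaces: local finiteness of
irreducible components, normalization, and the identity and maximum principles
\cite{GR}. Inner products are linear in the first variable. For Hermitian kernels,
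$A\preceq A'$ means that $A'-A$ is positive semidefinite. Products and exponentials
of kernels are taken pointwise.

\subsection{The space of columns}

Let $(g,p)$ be stable, and write $\iota(x)=g(x,\cdot)\in L^2[0,1]$. Let $D$ bound
the degrees of the graphs in the model, and put
$\Phi(f)=\bigoplus_{j=0}^Df^{\otimes j}$. The kernel $H_{ij}(x,y)$ is the integral
of a tensor power of $\iota(x)$, times a tensor power of $\iota(y)$, times a fixed
weight in $[0,1]$. By Cauchy-Schwarz it is a bounded bilinear form in these two
tensors. Thus
\[
L(x,y)=\ip{B\Phi(\iota x)}{\Phi(\iota y)}
\]
for a bounded real symmetric operator $B$, and $N$ has a similar expression.

The map $\xi\mapsto\ip{\xi}{\Phi(\iota\,\cdot)}$ into $L^2[0,1]$ is
Hilbert-Schmidt, and $\sigma$ is Lipschitz on $\R$. So by (\ref{EL}) the
distribution $\mu$ of $\iota$ has compact support $X\subset L^2[0,1]$. We regard
$L$, $N$ and $K$ as continuous kernels on $X$. Each $x\in X$ equals
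$f_x\circ\iota$, where
\[
f_x=\sigma(L(x,\cdot))\in C(X).
\]
Distinct points therefore have distinct $f_x$. For complex $f\in C(X)$ we write
$\Phi(f)$ for $\Phi(f\circ\iota)$. Theorem \ref{step} asserts that $X$ is finite.

By (\ref{hessian}), the integral operator $K+N$ on $L^2(X,\mu)$ has at most
$\ell+1$ positive eigenvalues. Their eigenfunctions are continuous and $\mu$ has
full support, so $K+N\preceq\sum_j\psi_j\otimes\psi_j$ on $X$ for finitely many
real continuous $\psi_j$. Put $\Psi_x=(\psi(x),\Phi(f_x))$, an element of a
complex Hilbert space $\cH$, and let $B$ act as zero on the $\psi$ coordinates.
Then, for some constant $C$,
\begin{equation}\label{adm}
L(z,w)=\ip{B\Psi_z}{\Psi_w},\qquad e^K=1+e^L,\qquad
K\preceq C\ip{\Psi}{\Psi}.
\end{equation}
From now on $\cH$ and $B$ are fixed. A map $\Psi:T\to\cH$ and a Hermitian kernel
$K$ on a set $T$ are called \emph{admissible} if (\ref{adm}) holds for some $C$,
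the first equation being the definition of $L$.

\subsection{Complexification}

\begin{lemma}\label{fock}
If $(\Psi,K)$ is admissible, then $K(z,w)=\tilde K(\Psi_z,\Psi_w)$ for a Hermitian
kernel $\tilde K(\xi,\eta)$ on all of $\cH$ which is entire in $(\xi,\bar\eta)$
and satisfies $\tilde K\preceq C'\ip{\cdot}{\cdot}$.
\end{lemma}

\begin{proof}
Let $C'=C+\|B\|$ and $\Gamma=C'\ip{\Psi}{\Psi}$. Both $\Delta=\Gamma-K$ and
$\Delta+L$ are positive semidefinite, and
\[
e^{\Delta}+e^{\Delta+L}=e^{\Gamma-K}(1+e^L)=e^\Gamma.
\]
By Schur's product theorem, $0\preceq\Delta\preceq e^\Delta\preceq e^\Gamma$. Now
$e^{\Gamma(z,w)}=\ip{\mathcal E(\Psi_z)}{\mathcal E(\Psi_w)}$ for the entire map
$\mathcal E(\xi)=\bigoplus_{n\ge0}(C'^n/n!)^{1/2}\xi^{\otimes n}$. Hence
$\Delta(z,w)=\ip{A\mathcal E(\Psi_z)}{\mathcal E(\Psi_w)}$ for an operator
$0\le A\le1$. Take
$\tilde K(\xi,\eta)=C'\ip{\xi}{\eta}-\ip{A\mathcal E(\xi)}{\mathcal E(\eta)}$.
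\end{proof}

\begin{lemma}\label{hull}
Let $(\Psi,K)$ be admissible on $T\sqcup V$, where $V$ may be empty. Let
$Y\subset T\sqcup V$ be a compact metric space on which $\Psi$ is continuous, and
let $E=\C^k\times C(Y)$. Suppose that each $z\in T$ is assigned a point
$(a_z,b_z)\in E$, and that for a continuous polynomial map $P:E\to\cH$,
\begin{equation}\label{fixed}
\Psi_z=P(a_z,b_z),\qquad b_z(y)=\sigma(L(z,y))\quad(y\in Y).
\end{equation}
Let $\cZ\subset E$ be the common zero set of the entire functions which vanish at
all these points. Then $\cZ$ is a locally finite dimensional analytic set, and its
closed bounded subsets are compact. With $\Psi=P$ on $\cZ$ and
$K=\tilde K(\Psi,\Psi)$, the pair $(\Psi,K)$ is admissible on $\cZ\sqcup V$, and
(\ref{fixed}) holds on $\cZ$.
\end{lemma}

\begin{proof}
For fixed $w$, the function $e^{K(z,w)}-1-e^{L(z,w)}$ is entire in $z\in E$ and
Hermitian in $(z,w)$. So its vanishing extends from $T$ to $\cZ$, one variable at
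a time. The inequality in (\ref{adm}) is given by Lemma \ref{fock}. The entire
relations $b(y)(1+e^{L(z,y)})=e^{L(z,y)}$ also extend to $\cZ$, which gives
(\ref{fixed}).

The map $\xi\mapsto\ip{\xi}{\Psi_{\cdot}}$ from $\cH$ to $C(Y)$ is compact. Hence
a bounded sequence in $\cZ$ has a subsequence along which $L(z,\cdot)$ converges
uniformly on $Y$. The limit avoids the poles of $\sigma$, since $b$ is bounded,
and so $b$ converges too. This proves compactness. For the same reason, the
derivative of $b-\sigma(L)$ with respect to $b$ is the identity minus a compact
operator. By the implicit function theorem, $\cZ$ lies locally in a finite
dimensional complex submanifold of $E$. Within that submanifold it is the zero set
of a family of holomorphic functions, and is therefore analytic.
\end{proof}

We call $\cZ$ the \emph{hull} of $T$.

\subsection{Bounded holomorphic functions}

In this subsection $Z$ is a noncompact connected normal complex space, and
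$H^\infty(U)$ is the ring of bounded holomorphic functions on $U$. If $U\subset Z$
is open and connected then it is irreducible, so $H^\infty(U)$ is an integral
domain.

A \emph{tract} is a connected open set $U\subset Z$ for which there are
$\chi\in H^\infty(U)$ and $c<1$ such that $\sup_U|\chi|>1$, while
$\limsup|\chi|\le c$ at each point of $\partial U$. In particular $Z$ is a tract.
\emph{No tract is relatively compact.} Otherwise $|\chi|$ would attain its maximum
in $U$, so $\chi$ would be constant, $\partial U$ would be empty, and $Z$ would be
compact.

\begin{lemma}\label{tract}
Let $U$ be a tract, $0\ne h\in H^\infty(U)$, and $\beta$ a bounded holomorphic map
from $U$ to a Hilbert space. For every $\eps>0$ there is a tract $U'\subset U$ on
which $|h|$ is bounded away from zero and $\beta$ has oscillation less than
$\eps$.
\end{lemma}

\begin{proof}
Put $\gamma=h\chi^n\,(1,\beta)$ and $\rho=\sup_U\|\gamma\|$. Since $h$ does not
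vanish identically on $\{|\chi|>1\}$, we have $\rho\to\infty$ as $n\to\infty$. Fix
$n$ so that $\limsup\|\gamma\|\le\rho/2$ on $\partial U$. For $0<\eta<\rho/2$
choose $z_1$ with $\|\gamma(z_1)\|>\rho-\eta$, and let
$e=\gamma(z_1)/\|\gamma(z_1)\|$. Let $U'$ be the component of
$\{\re\ip{\gamma}{e}>\rho-\eta\}$ containing $z_1$. Its closure lies in $U$, and a
constant multiple of $\exp\ip{\gamma}{e}$ shows that it is a tract.

On $U'$ we have $\|\gamma\|>\rho/2$. So $|h\chi^n|$, and hence $|h|$, has a
positive lower bound independent of $\eta$. Also
$\|\gamma-\rho e\|^2\le2\rho\eta$. As $\beta$ is the quotient of the two
components of $\gamma$, its oscillation is $O(\sqrt\eta)$.
\end{proof}

\begin{lemma}\label{landau}
Let $V$ be a connected complex space. Let $L$ and $K$ be functions on $Z\times V$,
holomorphic in $(z,\bar w)$, with $e^K=1+e^L$. Suppose that $L(z,\cdot)$ is
nonconstant for some $z$. Then every tract contains a tract $U$ such that $L$, $K$
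and $\sigma(L)$ are bounded on $U\times Q$ for each compact $Q\subset V$.
\end{lemma}

\begin{proof}
The function $W=\sigma(L)=1-e^{-K}$ takes values in $\C\setminus\{0,1\}$. Choose
an antiholomorphic map $w(\zeta)$ from the unit disc to $V$ such that the
holomorphic function $\omega_z(\zeta)=W(z,w(\zeta))$ has $\omega_z'(0)\ne0$ for
some $z$. Put $w_0=w(0)$. Landau's theorem, in the form given in \cite{He}, says
that a holomorphic function on the disc omitting $0$ and $1$ satisfies
\[
|\omega'(0)|\le2|\omega(0)|\bigl(\bigl|\log|\omega(0)|\bigr|+A\bigr),
\]
with $A$ an absolute constant. Apply this to $\omega_z$ and to $1-\omega_z$. It
shows that
\[
h(z)=\frac{\omega_z'(0)^3}{\omega_z(0)^2(1-\omega_z(0))^2}
\]
is a nonzero element of $H^\infty(Z)$, and that $h(z)\to0$ whenever $W(z,w_0)$
tends to $0$, $1$ or $\infty$.

By Lemma \ref{tract} we may pass to a tract on which $|h|$ is bounded below, so
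that $W(z,w_0)$ stays in a compact subset of $\C\setminus\{0,1\}$. We may then
pass to a tract $U$ on which it stays in a small closed disc avoiding $0$ and $1$.
Since $U$ is connected, $L(z,w_0)$ stays in a compact subset of
$\C\setminus(\pi i+2\pi i\Z)$, and $K(z,w_0)$ in a compact subset of
$\C\setminus2\pi i\Z$.

These two domains contain all the values of $L$ and of $K$ respectively, and their
hyperbolic metrics are complete. The Kobayashi pseudodistance of $V$ is finite and
continuous, and is not increased by holomorphic or antiholomorphic maps
\cite{Ko}. So $L(U\times Q)$ and $K(U\times Q)$ are relatively compact in the
respective domains.
\end{proof}

The last lemma lets us replace a list of functions by a simpler one. Let
$a_0=1,a_1,\dots,a_k$ be holomorphic on a tract $U$, and let $\mathbb F$ be the
field of fractions of $H^\infty(U)$. A \emph{projection over $U$} is an
$\mathbb F$-linear map $\lambda$ from the $\mathbb F$-span of the $a_\alpha$ to
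$\mathbb F$, with $\lambda(1)=1$. Write $a_\alpha^\lambda=\lambda(a_\alpha)$. These
functions have a common denominator in $H^\infty(U)$, and we let $U^\lambda$ be
the set where it is nonzero. Projections exist, and if $a_k\notin\mathbb F$ there
is one with $a_k^\lambda=0$.

\begin{lemma}\label{project}
Let $\Theta$ be a bounded holomorphic map from $U$ to a Hilbert space. For
$z\in U^\lambda$, the vector $(a_\alpha^\lambda(z)\Theta_z)_{\alpha=0}^k$ lies in
the closed span of the vectors $(a_\alpha(w)\Theta_w)_{\alpha=0}^k$, $w\in U$.
\end{lemma}

\begin{proof}
A vector $(\xi_\alpha)$ orthogonal to that span gives a relation
$\sum_\alpha a_\alpha\ip{\Theta}{\xi_\alpha}=0$ with coefficients in
$H^\infty(U)$. Applying $\lambda$ gives
$\sum_\alpha a^\lambda_\alpha\ip{\Theta}{\xi_\alpha}=0$.
\end{proof}

\subsection{Removing coefficients}

Fix a complex space $V$ with finitely many connected components, a holomorphic map
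$\Psi:V\to\cH$, and a compact set $Y\subset V$. A \emph{family of order $k$}
consists of a connected complex manifold $U$, holomorphic functions
$a_0=1,a_1,\dots,a_k$ on $U$, a holomorphic map $b:U\to C(Y)$, continuous
polynomial maps $P_\alpha:C(Y)\to\cH$, and a kernel $K$ on $U\sqcup V$. We put
\[
\Psi_z=\sum_{\alpha=0}^ka_\alpha(z)P_\alpha(b_z)\qquad(z\in U),
\]
and require the following.
\begin{enumerate}
\item[(i)] $(\Psi,K)$ is admissible on $U\sqcup V$.
\item[(ii)] $b_z(y)=\sigma(L(z,y))$ for $y\in Y$, and $b$ is not constant on $U$.
\item[(iii)] For each component of $V$ there is $z\in U$ such that $L(z,\cdot)$ is
nonconstant on that component.
\end{enumerate}

\begin{proposition}\label{nofamily}
There is no such family.
\end{proposition}

\begin{proof}
Take a family of least order $k\ge0$, and form the hull of $U$ with coordinates
$(a_1,\dots,a_k,b)$. The image of $U$ lies in one irreducible component of the
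hull. Let $Z$ be the normalization of that component. By Lemma \ref{hull},
conditions (i)--(iii) hold with $Z$ in place of $U$, the kernels are holomorphic
in $(z,\bar w)$, and subsets of $Z$ on which $(a,b)$ is bounded are relatively
compact. Since $b$ is nonconstant, $Z$ is not compact.

\medskip\noindent\emph{Step 1: bounding $b$.}
Apply Lemma \ref{landau} to each component of $V$ in turn. Apply it also with $Z$
as the second factor, unless $L(z,\cdot)$ is constant on $Z$ for every $z$. In
that exceptional case $L$ is constant on $Z\times Z$, being Hermitian, and so is
$K$, by continuity. We obtain a tract $U_1$ on which $b$ is bounded, and on which
$L(\cdot,w)$ and $K(\cdot,w)$ are bounded for each $w\in Z\sqcup V$.

\medskip\noindent\emph{Step 2: projections preserve $L$.}
Let $\lambda$ be a projection over a tract $U'\subset U_1$, and put
$\Psi^\lambda=\sum_\alpha a_\alpha^\lambda P_\alpha(b)$. We claim that
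\begin{equation}\label{preserve}
\ip{B\Psi^\lambda_z}{\Psi_w}=L(z,w),\qquad
\ip{B\Psi^\lambda_z}{\Psi^\lambda_{z'}}=L(z,z')
\end{equation}
for $z,z'\in U'^\lambda$ and $w\in Z\sqcup V$. Indeed
$L(\cdot,w)=\sum_\alpha a_\alpha\ip{BP_\alpha(b)}{\Psi_w}$ is a relation among the
$a_\alpha$ with coefficients in $H^\infty(U')$, and applying $\lambda$ gives the
first identity. By Lemma \ref{project} with $\Theta=(P_\alpha(b))_\alpha$, the
vector $\Psi^\lambda_{z'}$ is in the closed span of the $\Psi_w$, $w\in U'$. So the
first identity gives
\[
\ip{B\Psi^\lambda_z}{\Psi^\lambda_{z'}}=\ip{B\Psi_z}{\Psi^\lambda_{z'}}
=\overline{L(z',z)}=L(z,z').
\]

\medskip\noindent\emph{Step 3: a bounded factorization of $K$.}
Take any projection $\lambda$ over $U_1$. By Lemma \ref{tract}, pass to a tract on
which its denominator is bounded below, so that $\Psi^\lambda$ is bounded. Then
pass to a tract $U_2$ on which $\Psi^\lambda$ has oscillation less than a small
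$\eps$. Fix $z_0\in U_2$, and put $\xi=\Psi^\lambda_{z_0}$,
$\delta_z=\Psi^\lambda_z-\xi$ and $L_0=L(z_0,z_0)\in\R$. By (\ref{preserve}),
\[
L(z,z')-L_0=\ip{B_1\theta_z}{\theta_{z'}},\qquad
\theta_z=\begin{pmatrix}\eps^{-1/2}\delta_z\\ \eps^{1/2}\xi\end{pmatrix},\qquad
B_1=\begin{pmatrix}\eps B&B\\ B&0\end{pmatrix}.
\]
Here $\|\theta_z\|=O(\sqrt\eps)$ and $\|B_1\|\le2\|B\|$. If $\eps$ is small we may
rescale so that $\|B_1\|\le1$ and $\|\theta_z\|\le1/2$.

The Taylor series $\log(1+e^{L_0+x})=\sum c_nx^n$ has radius of convergence at
least $\pi$, so the $c_n$ are bounded. Since $K(z_0,z_0)$ is real and $U_2$ is
connected, $K=\sum c_n(L-L_0)^n$ on $U_2\times U_2$. That is,
\begin{equation}\label{factor}
K(z,z')=\ip{B_2\Theta_z}{\Theta_{z'}},\qquad
\Theta_z=\bigoplus_n\theta_z^{\otimes n},\qquad
B_2=\bigoplus_nc_nB_1^{\otimes n},
\end{equation}
where $B_2$ is bounded and $\Theta$ is bounded and holomorphic on $U_2$.

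\medskip\noindent\emph{Step 4: lowering the order.}
Suppose every $a_\alpha$ were a quotient of elements of $H^\infty(U_2)$. Lemma
\ref{tract} would then give a tract on which $(a,b)$ is bounded. That tract would
be relatively compact, which is impossible. Hence $k\ge1$, and after renumbering
there is a projection $\lambda$ over $U_2$ with $a_k^\lambda=0$. Let $U_3$ be a
nonempty connected open set of regular points of $U_2^\lambda$.

We claim that $U_3$, with the coefficients
$a^\lambda_0,\dots,a^\lambda_{k-1}$ and the same $b$, $P_\alpha$ and $K$, is a
family of order $k-1$. By (\ref{preserve}) the kernel $L$ is unchanged. Conditions
(ii) and (iii) pass from $Z$ to $U_3$ by the identity principle. It remains to
check that $K\preceq C\ip{\Psi}{\Psi}$ survives when $\Psi$ is replaced by
$\Psi^\lambda$ on $U_3$.

Let $\gamma$ and $\gamma'$ be finite complex linear combinations of points of
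$U_2$ and $V$ respectively, and extend functions and kernels to them by
(sesqui)linearity. By (\ref{factor}), the inequality for $\Psi$ reads
\begin{equation}\label{quadratic}
\ip{B_2\Theta(\gamma)}{\Theta(\gamma)}+2\re K(\gamma,\gamma')+K(\gamma',\gamma')
\le C\Bigl\|\sum_\alpha\bigl(a_\alpha P_\alpha(b)\bigr)(\gamma)
+\Psi(\gamma')\Bigr\|^2 .
\end{equation}
Fix $\gamma'$. The map
$\hat\Theta=\bigl(\Theta,\,K(\cdot,\gamma'),\,(P_\alpha(b))_\alpha\bigr)$ is
bounded and holomorphic on $U_2$. Both sides of (\ref{quadratic}) are continuous
functions of the vector $\bigl((a_\alpha\hat\Theta)(\gamma)\bigr)_\alpha$, and the
left side depends only on its component $\alpha=0$. So the inequality holds on the
closure of the space of such vectors. By Lemma \ref{project}, that closure contains
$\bigl((a^\lambda_\alpha\hat\Theta)(\gamma)\bigr)_\alpha$ for every $\gamma$
supported in $U_3$. Since $a_0^\lambda=1$, we obtain (\ref{quadratic}) with
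$a^\lambda_\alpha$ in place of $a_\alpha$. This proves the claim, and contradicts
the choice of $k$.
\end{proof}

\subsection{Proof of Theorem \ref{step}}

Apply Lemma \ref{hull} with $T=Y=X$ and $V$ empty, using the coordinates
$(\psi(x),f_x)$. We write $(\psi(z),f_z)$ for the coordinates of any point $z$ of
the hull. The compact set $X$ meets only finitely many of its irreducible
components, and only finitely many of its connected components.

Suppose that $X$ is infinite. Then some irreducible component contains two points
of $X$. Let $U$ be its regular locus, a connected manifold on which $f_z$ is not
constant. Call a connected component of the hull \emph{active} if it meets $X$ and
$L(z,\cdot)$ is nonconstant on it for some $z\in U$. Let $V$ be the union of the
active components, let $Y=X\cap V$, and put $b_z=f_z|_Y$.

Pick points $x_1,\dots,x_m\in X$, one from each of the other components which meet
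$X$. For $z\in U$, the function $f_z$ is constant on the part of $X$ in the $j$th
of these, with value
\[
q_j(z)=\sigma(y_j(z)),\qquad y_j(z)=L(z,x_j).
\]
Thus $\Psi_z=(\psi(z),\Phi(f_z))$ is a finite sum of monomials in $\psi(z)$ and
$q(z)$, multiplied by polynomial maps of $b_z$. If $b$ were nonconstant we would
have a family on the formal disjoint union $U\sqcup V$, contrary to Proposition
\ref{nofamily}.

Hence $b$ is constant, or $Y$ is empty. Then $q$ is nonconstant. Moreover each
$y_j$ is a polynomial in $q_1,\dots,q_m$, because $B$ ignores the $\psi$
coordinates. Restrict to a holomorphic disc on which $q$ is nonconstant. Number
the $y_j$ so that $y_1,\dots,y_r$ is a maximal subset which is linearly
independent over $\mathbb Q$ modulo constants. Then $r\ge1$. Ax's theorem
\cite{Ax} states that for such functions the field
\[
\C(y_1,\dots,y_r,e^{y_1},\dots,e^{y_r})
\]
has transcendence degree at least $r+1$ over $\C$. But every $e^{y_j}$ is algebraic
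over $\C(e^{y_1},\dots,e^{y_r})$. Therefore so is every $q_j$, and so is every
$y_j$. The transcendence degree is thus at most $r$. This contradiction shows that
$X$ is finite. \qed

\section{Phase space}
\label{SEC:space}

We can now state the main result.

\begin{theorem}\label{main}
In any model whose phase space $\cP$ has nonempty interior, the union of the
phases is open and dense in $\cP$. At every point of every phase, all maximizers
are multipodal. Furthermore there is an open dense subset of $\cP$, near each
point of which a maximizer can be chosen with a fixed number of podes, and with
pode sizes and values depending analytically on $\tau$.
\end{theorem}

Lemma \ref{supported} and Theorem \ref{step} give multipodal maximizers at the
supported points. These are dense, but so far they could form a countable set,
with slopes and numbers of podes unbounded in every region. We need multipodal
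maximizers throughout an open set.

A slope can be large only in directions orthogonal to $R(g)$, and such directions
do not enter the Euler-Lagrange equation. If they do not enter the second
derivative either, we can discard them and pass to limits. If they do, a second
order variation moves $\tau$ in a new direction at a linear cost in entropy. This
produces a monotone function, whose points of differentiability carry maximizers
of higher rank.

\subsection{Degenerate maximizers}

Call a graphon $g$ \emph{curved} if $d^2t_g(w,w)\notin R(g)$ for some
$w\in\ker dt_g$, and \emph{flat} otherwise. Define
\[
r(g)=\begin{cases}2\rank g&\text{if $g$ is flat,}\\
2\rank g+1&\text{if $g$ is curved.}\end{cases}
\]
This number is unchanged by relabeling. Let $\mathcal C_k$ be the cone of vectors
$\eta=(\eta',\eta_{k+1})\in\R^k\times\R$ with $|\eta'|\le\eta_{k+1}$.

\begin{lemma}\label{local}
Let $g_0$ have rank $k$. There are $\eps,\eta_0,C>0$, and if $g_0$ is curved a
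surjective linear map $\pi:\R^\ell\to\R^{k+1}$, such that the following hold
whenever $\|g-g_0\|_1\le\eps$.
\begin{enumerate}
\item[(a)] $r(g)\ge r(g_0)$.
\item[(b)] If $\rank g=k$ and $d\cS_g=p\cdot dt_g$, then the orthogonal projection
$\bar p$ of $p$ onto $R(g)$ satisfies $|\bar p|\le C$.
\item[(c)] Suppose that $g_0$ is curved and $g$ is as in (b). For each
$\eta\in\mathcal C_k$ with $|\eta|\le\eta_0$ there is a graphon $g'$ with
\[
\pi\bigl(t(g')-t(g)\bigr)=\eta,\qquad
|t(g')-t(g)|+|\cS(g')-\cS(g)|\le C|\eta|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose variations $v_1,\dots,v_k$ whose images under $dt_{g_0}$ are a basis of
$R(g_0)$. Their images under $dt_g$ are uniformly independent for $g$ near $g_0$.
So $\rank g\ge k$, and in the case of equality they are a basis of $R(g)$. Since
$\bar p\cdot dt_g(v_i)=d\cS_g(v_i)$ is bounded, (b) follows. If $g_0$ is flat, or
if $\rank g>k$, then (a) is clear.

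Now let $g_0$ be curved, as witnessed by $w$, and let $\rank g=k$. There is a
unique vector $w_g=w-\sum c_i(g)v_i$ in $\ker dt_g$, and $c_i(g)\to0$ as
$g\to g_0$. Then $d^2t_g(w_g,w_g)$ is close to $d^2t_{g_0}(w,w)$, and so lies
outside $R(g)$. This completes the proof of (a).

Let $\pi$ send $dt_{g_0}(v_1),\dots,dt_{g_0}(v_k),\frac12d^2t_{g_0}(w,w)$ to the
standard basis of $\R^{k+1}$. For small $\zeta$ with $\zeta_{k+1}\ge0$, consider
the variation $v=\sum_{i\le k}\zeta_iv_i+\sqrt{\zeta_{k+1}}\,w_g$. We have
$dt_g(w_g)=0$, and hence $d\cS_g(w_g)=0$. So, uniformly in $g$,
\begin{align*}
t(g^v)-t(g)&=\sum_{i\le k}\zeta_i\,dt_g(v_i)
+\tfrac12\zeta_{k+1}\,d^2t_g(w_g,w_g)+O(|\zeta|^{3/2}),\\
\cS(g^v)-\cS(g)&=O(|\zeta|).
\end{align*}
If $\eps$ and $|\zeta|$ are small, then $\pi(t(g^v)-t(g))=\zeta+e(\zeta)$ with $e$
continuous and $|e(\zeta)|\le|\zeta|/4$. For $0\ne\eta\in\mathcal C_k$, the ball
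$|\zeta-\eta|\le|\eta|/2$ lies in the half-space $\zeta_{k+1}>0$, and the map
$\zeta\mapsto\eta-e(\zeta)$ sends this ball into itself. A fixed point, given by
Brouwer's theorem, proves (c).
\end{proof}

\begin{proposition}\label{open}
Every nonempty open set $O\subset\cP$ contains a nonempty open set $U$ such that
each $\tau\in U$ has a multipodal maximizer.
\end{proposition}

\begin{proof}
Let $m(\tau)$ be the least value of $r$ among the maximizers at $\tau$. Choose a
supported point $\tau_0\in O$ at which $m$ takes its largest value $m_*$ among
supported points of $O$.

\medskip\noindent\emph{Step 1: localizing near one graphon.}
Let $\delta_1$ be the $L^1$ distance, with the infimum taken over relabelings. By
Lemma \ref{compact} the maximizers at $\tau_0$ form a compact set in this
pseudometric. Cover it by finitely many open balls $N_i$, centered at maximizers
$g_i$, of radius $\eps_i/2$, where $\eps_i$ is given by Lemma \ref{local}. By
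Lemma \ref{compact} again, there is $\eta>0$ such that every graphon with
$|t(g)-\tau_0|<\eta$ and $\cS(g)>s(\tau_0)-\eta$ lies in some $N_i$. Lemma
\ref{quasi} now gives a nonempty open set $U_0\subset O$ over which \emph{all}
maximizers lie in $\bigcup N_i$.

Each supported $\tau\in U_0$ has a maximizer $g_\tau$ with $r(g_\tau)\le m_*$. If
$g_\tau\in N_i$, then Lemma \ref{local}(a) gives
\[
m_*\le r(g_i)\le r(g_\tau)\le m_* ,
\]
so equality holds. The supported points are dense in $U_0$ and there are finitely
many balls. Hence one ball, with center $g_0$ say, contains $g_\tau$ for all
$\tau$ in a set $D$ of supported points which is dense in a nonempty open set
$U\subset U_0$. Let $k=\rank g_0$. The graphons $g_\tau$, $\tau\in D$, have rank
$k$, and they are flat or curved according as $g_0$ is. Let $p_\tau$ be a slope at
$\tau$. Its projection $\bar p_\tau$ onto $R(g_\tau)$ is bounded, by Lemmas
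\ref{supported} and \ref{local}(b), and $d\cS=\bar p_\tau\cdot dt$ at $g_\tau$.

Now let $\tau\in U$ be arbitrary. By Lemmas \ref{quasi} and \ref{compact} there
are $\tau_n\in D$ such that, after relabeling,
\begin{equation}\label{limit}
g_{\tau_n}\to g\ \text{ in }L^1,\qquad\bar p_{\tau_n}\to\bar p,
\end{equation}
where $g$ is a maximizer at $\tau$. A relabeling of $g$ lies in the neighborhood of
$g_0$ given by Lemma \ref{local}, so $\rank g\ge k$. Rank cannot increase in a
limit, so $\rank g=k$. Also $d\cS_g=\bar p\cdot dt_g$.

\medskip\noindent\emph{Step 2: the flat case.}
Suppose that $g_0$ is flat, and let $\tau\in D$. The vector $p_\tau-\bar p_\tau$ is
orthogonal to $R(g_\tau)$, and therefore to $d^2t_{g_\tau}(v,v)$ for every
$v\in\ker dt_{g_\tau}$. By Lemma \ref{supported},
$d^2(\cS-\bar p_\tau\cdot t)\le0$ on that kernel, so $(g_\tau,\bar p_\tau)$ is
stable. Stability is a closed condition, so the limit $(g,\bar p)$ in
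(\ref{limit}) is stable. By Theorem \ref{step}, $g$ is multipodal. This proves the
proposition in the flat case.

\medskip\noindent\emph{Step 3: the curved case is impossible.}
Suppose that $g_0$ is curved, so that $m_*=2k+1$. Let $\pi$ be as in Lemma
\ref{local}. Take a closed ball in $U$, with center $\tau_1$ and radius $\rho$, and
put $A=4/\rho^2$. For $\xi$ in a small ball $\Xi$ about $\pi\tau_1$, define
\[
G(\xi)=\max\bigl\{s(\tau)-A|\tau-\tau_1|^2:\ |\tau-\tau_1|\le\rho,\
\pi\tau=\xi\bigr\}.
\]
If $\Xi$ is small enough then $G\ge-1/2$ on $\Xi$. Since $s\le1/2$, any $\tau$
attaining the maximum satisfies $|\tau-\tau_1|\le\rho/2$.

Apply Lemma \ref{local}(c) to the maximizer at this $\tau$ found in Step 1. After
shrinking $\Xi$ we get a constant $C'$ such that
\[
G(\xi+\eta)\ge G(\xi)-C'\eta_{k+1}
\qquad(\xi,\ \xi+\eta\in\Xi,\quad\eta\in\mathcal C_k).
\]
Use linear coordinates whose basis vectors lie in $\mathcal C_k$. On a small cube,
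$G(\xi)+C'\xi_{k+1}$ is then nondecreasing in each coordinate. By the theorem of
Chabrillac and Crouzeix \cite{CC}, a real function which is nondecreasing in each
of its variables is Fr\'echet differentiable almost everywhere. So $G$ is
differentiable on a set of positive measure.

For each $M$, the $M$-podal graphons with positive pode sizes and with values in
$(0,1)$ are parametrized by a finite dimensional manifold, on which $\pi\circ t$
is smooth. By Sard's theorem, almost every $\xi$ is a regular value of all these
maps. Choose such a $\xi$ at which $G$ is differentiable, and let $\tau$ attain
$G(\xi)$. For $\tau'$ near $\tau$,
\[
s(\tau')\le G(\pi\tau')+A|\tau'-\tau_1|^2,
\]
with equality at $\tau'=\tau$. Thus $\tau$ is a supported point of $O$. By Lemma
\ref{supported} and Theorem \ref{step}, \emph{every} maximizer at $\tau$ is
multipodal, with values in $(0,1)$. Changes of its pode sizes and values are
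realized by variations $(u,\phi)$. Since $\xi$ is a regular value, every such
maximizer has rank at least $k+1$. Therefore $m(\tau)\ge2k+2>m_*$, contradicting
the choice of $\tau_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Points of phases are supported, so the assertion about all maximizers follows from
Lemma \ref{supported} and Theorem \ref{step}. By Lemma \ref{quasi}, the interior
of $\cP$ is dense in $\cP$. It is therefore enough to find, inside any nonempty
open $O\subset\cP$, an open set on which $s$ and a choice of maximizer are
analytic.

Take $U\subset O$ from Proposition \ref{open}. Let $F_M$ be the set of points of
$U$ which have an $M$-podal maximizer, empty podes being allowed. The $F_M$ cover
$U$, so by Baire's theorem one of them is dense in some ball $U'\subset U$. Given
$\tau\in U'$, Lemma \ref{quasi} provides $\tau_n\in F_M$ with $\tau_n\to\tau$ and
$s(\tau_n)\to s(\tau)$. The parameters of $M$-podal graphons range over a compact
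set, on which $t$ and $\cS$ are continuous. Hence $\tau\in F_M$.

Thus, throughout $U'$, the number $s(\tau)$ is the maximum of
$\frac12\sum_{i,j\le M}c_ic_jS(g_{ij})$ over pode sizes $c_i$ and values $g_{ij}$
satisfying polynomial constraints. The function $s|_{U'}$ and the set of optimal
parameters are therefore definable in the real field with exponentiation and
restricted analytic functions. This structure is o-minimal and has analytic cell
decomposition \cite{DM}. In particular a definable family of nonempty sets has a
definable selection, and a definable map on an open set is analytic on a dense
open subset. So $s$ and a choice of optimal parameters are analytic on a dense open
subset of $U'$. On a suitable smaller open set each $c_i$ is either positive or
identically zero, and we discard the empty podes. \qed

\section{Monotonicity}

We now take $t=(t_{K_2},t_H)$, where $H$ is a graph with $m$ edges. Since $\cP$
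has interior, $H$ has a vertex of degree at least two. The Erd\H{o}s-R\'enyi curve
is $\tau_2=\tau_1^m$. The proof below uses a weighted form of the familiar move
which replaces two neighborhoods by their union and intersection; see \cite{BP}.

\begin{theorem}\label{monotone}
Let $\tau$ be a supported point, for instance a point of a phase, with
$\tau_2>\tau_1^m$. The podes of any maximizer at $\tau$ can be ordered so that the
maximizer is nondecreasing in each variable.
\end{theorem}

\begin{proof}
Let $p$ be a slope at $\tau$ and $g$ a maximizer. Then $g$ is multipodal, with
values in $(0,1)$. The graphons $(1-\theta)g+\theta\tau_1$, $0\le\theta\le1$, have
edge density $\tau_1$ and entropy at least $\cS(g)$. Their $H$-densities take all
values in $[\tau_1^m,\tau_2]$. So (\ref{support}) gives $p_2\le0$. If $p_2=0$, then
(\ref{EL}) makes $g$ constant, which puts $\tau$ on the curve. Hence $p_2<0$.

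Suppose that two podes have columns $f$ and $f'$, neither of which is everywhere
at least the other. Remove measure $\eps$ from each. Create two new podes of
measure $\eps$, joined to the old podes by $f\vee f'$ and $f\wedge f'$, and among
themselves with probability $1/2$. The edge density and entropy change by
$O(\eps^2)$. The $H$-density changes by
\[
\eps\,[\Lambda(f\vee f')+\Lambda(f\wedge f')-\Lambda(f)-\Lambda(f')]+O(\eps^2),
\]
where
\[
\Lambda(f)=\sum_{i\in V(H)}\int\prod_{j\sim i}f(x_j)
\prod_{jl\in E(H-i)}g(x_j,x_l)\,dx .
\]
Fix $i$ and the variables $x_j$. Let $\alpha\ge\alpha'$ be the products of $f(x_j)$
and of $f'(x_j)$ over the neighbors of $i$ at which $f\ge f'$. Let
$\beta\le\beta'$ be the corresponding products over the other neighbors. The
contribution to the bracket is $(\alpha-\alpha')(\beta'-\beta)$ times a positive
weight. This is nonnegative, and it is positive on a set of positive measure when
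$i$ has degree at least two.

So $t_H$ increases to first order. Since $p_2<0$, (\ref{support}) forces the
entropy to decrease to first order, a contradiction. The columns are therefore
totally ordered, and we order the podes accordingly.
\end{proof}

\section{Conclusion}

Every model of dense graphs with finitely many constraints, and with a phase space
of full dimension, has a phase diagram. Outside a closed nowhere dense set the
entropy is analytic, and is locally the value of a finite dimensional optimization
over block models.

This bears on the comparison with quasicrystals made in \cite{KRRS1}. Finitely
forcible graphons \cite{LS} provide maximizers with infinitely many vertex types
on the boundary of suitable phase spaces. By Theorem \ref{main} such graphons
cannot give rise to a phase. Nor can they give rise to an open region which has no
phases at all, since the constraint values that admit a nonmultipodal maximizer
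are nowhere dense. Exponential random graph models give nothing further: a
maximizer of $\cS-p\cdot t$ is a maximizer at a supported point, so Theorem
\ref{step} applies to it.

There are two things that we have not shown. First, our proof of density is
topological, and does not bound the measure of the exceptional set.

\medskip\noindent{\bf Question 1.} Does the complement of the phases always have
Lebesgue measure zero?

\medskip
Second, we have used the definition of a phase from \cite{KRRS1,KRRS2}. The
definition in \cite{RS3} also requires the maximizer to be unique up to
equivalence, and our arguments do not exclude two inequivalent analytic families
of maximizers over the same open set.

\medskip\noindent{\bf Question 2.} For which models is the maximizer unique on an
open dense set? Is this so for edges and triangles?

\end{document}
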